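# A relative form of Meyer's theorem on Schwartz algebras of reductive p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meyer proved that the derived category of tempered representations of a reductive p-adic group embeds fully faithfully in the derived category of smooth representations. This is an acyclicity statement about the diagonal subgroup of $G\times G$. We prove the same statement for every reductive subgroup $H\subset G$ such that $L^2(H\backslash G)$ is tempered. The method also shows that $H$-integrability of matrix coefficients forces the higher Ext groups over $H$ to vanish. This proves the expected Ext-vanishing for all tempered and strongly tempered pairs with $H$ reductive.

## 1. Introduction

Let $F$ be a non-Archimedean local field of any characteristic. Let $G$ be the group of $F$-points of a linear algebraic group with reductive identity component, and let $\mathcal B$ be its extended Bruhat–Tits building. Fix $o\in\mathcal B$, and put $\ell(g)=1+d(o,go)$ and $\|f\|_k=\|\ell^kf\|_{L^2(G)}$.

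We write $\mathcal H(G)$ for the Hecke algebra. The Schwartz algebra $\mathcal S(G)$ is the union, over compact open subgroups $U$, of the Fréchet spaces of bi-$U$-invariant functions with all $\|f\|_k$ finite. A subset is *bounded* if it is bounded in one of these spaces. As in [M], $\mathcal S(G)$-modules are essential bornological modules, and resolutions are required to have bounded contracting homotopies.

### Known results

The main theorem of [M] says that $\mathsf{Der}(\mathcal S(G))\to\mathsf{Der}(G)$ is fully faithful. By [M, §4.2], this is equivalent to the statement that convolution induces a bounded homotopy equivalence
$$\mathbb C\mathbin{\hat\otimes}^{\mathbb L}_{G}\mathcal S(G\times G)\simeq\mathcal S(G).\tag{1}$$
Opdam and Solleveld proved an analogue for affine Hecke algebras [OS1] and computed Ext groups between tempered representations [OS2]. In [OS3] they gave another proof of Meyer's theorem and of its algebraic counterpart due to Schneider and Zink. All these results concern the group case.

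For other subgroups $H\subset G$, the work of Prasad [P] and Wan [W] leads to the following expectation, stated in [Y, §1.1]. If all discrete series (respectively, all tempered representations) $\pi$ have $H$-integrable matrix coefficients, then $\operatorname{Ext}^n_H(\pi,\mathbb C)=0$ for these $\pi$ and all $n>0$. Here one works modulo the common split centre. This is known for particular families:

- Rankin–Selberg pairs [CS];
- Gan–Gross–Prasad pairs [C];
- triple products [CF];
- the linear and Galois pairs $(\mathrm{GL}_{2n},\mathrm{GL}_n\times\mathrm{GL}_n)$ and $(\mathrm{GL}_n(E),\mathrm{GL}_n(F))$ [Y].

I know of no previous general result, and of no extension of (1) to general homogeneous spaces.

### New results

Call a closed subgroup $H\subset G$ *convex cocompact* if it acts cocompactly on a nonempty closed convex set $Y\subset\mathcal B$.

The $F$-points of any algebraic subgroup with reductive identity component form such a subgroup. Indeed, the extended building of the identity component embeds equivariantly and isometrically in $\mathcal B$ [L, Theorem 2.2.1]. Its image has finitely many $H$-translates $Y_i$, and we take for $Y$ a nonempty sublevel set of $\sum_i d(\cdot,Y_i)$. Cocompact lattices in these groups are further examples.

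**Throughout, $H$ is closed, unimodular and convex cocompact.** It need not be spherical. Put $X=H\backslash G$ and
$$If(Hg)=\int_Hf(hg)\,dh .$$
These integrals extend boundedly from $\mathcal H(G)$ to $\mathcal S(G)$ exactly when $L^2(X)$ is tempered (Lemma 6). So temperedness is necessary for an analogue of (1). We show that it is sufficient. When it holds, we define $\mathcal S(X)=I(\mathcal S(G))$, with the quotient bornology.

**Theorem 1.** *Suppose that $L^2(X)$ is tempered.*

*(a) The map $I$ induces a bounded homotopy equivalence*
$$\mathbb C\mathbin{\hat\otimes}^{\mathbb L}_H\mathcal S(G)\simeq\mathcal S(X).$$
*In particular, $H_n(H,\mathcal S(G))=0$ for $n>0$ and $H_0(H,\mathcal S(G))=\mathcal S(X)$.*

*(b) For every right $\mathcal S(G)$-module $M$ and every $n\ge0$,*
$$\operatorname{Ext}^n_{\mathcal S(G)}(\mathcal S(X),M)\cong\operatorname{Ext}^n_G(C_c^\infty(X),M).$$

*(c) Let $\Xi$ be Harish-Chandra's function on $G$. If $\int_H\Xi\,\ell^k<\infty$ for all $k$, then $\mathcal S(X)$ is a projective $\mathcal S(G)$-module. Hence the groups in (b) vanish for $n>0$.*

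*(d) Suppose that $\operatorname{char}F\ne2$, $G$ is connected, and $H=G^\theta$ for an $F$-involution $\theta$. Then $\mathcal S(X)$ is the usual Harish-Chandra Schwartz space of $X$, with its usual bornology.*

For the diagonal in $G\times G$, the map $I$ is convolution, up to inverting one variable. It is bounded, with a bounded section on $\mathcal S(G)$ [M, §4.2]. So in this case (a) is precisely (1), that is, Meyer's theorem.

**Theorem 2.** *Let $V$ and $W$ be admissible representations of $G$ and $H$ respectively. Suppose that all the integrals*
$$\beta(v\otimes w,\tilde v\otimes\tilde w)=\int_H\langle hv,\tilde v\rangle\langle hw,\tilde w\rangle\,dh$$
*converge absolutely. Then*
$$H_n(H,V\otimes W)=0\quad\text{and}\quad\operatorname{Ext}^n_H(V,\tilde W)=0\qquad(n>0),$$
*and $\beta$ induces a nondegenerate pairing $(V\otimes W)_H\times(\tilde V\otimes\tilde W)_H\to\mathbb C$.*

No unitarity or finite multiplicity is assumed. When the multiplicity is finite, the last assertion says that every invariant linear form arises by integrating matrix coefficients. Results of that kind for certain spherical pairs are in [SV, §6.4] and [Z].

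**Corollary 3.** *Let $H\subset G$ be a reductive algebraic subgroup, and let $A\subset H$ be a split torus that is central in $G$. If $\pi$ is an admissible representation of $G/A$ whose matrix coefficients are integrable on $H/A$, then $\operatorname{Ext}^n_{H/A}(\pi,\mathbb C)=0$ for $n>0$.*

This is Theorem 2 for $H/A\subset G/A$ and $W=\mathbb C$. It proves the expectation above for all reductive $H$. By the integrability results of [GO], in characteristic zero it covers discrete series for every Galois pair. It also covers tempered representations for $(\mathrm{GL}_n,\mathrm O_n)$, $(\mathrm U_n,\mathrm O_n)$ and $(\mathrm{Sp}_{2n},\mathrm U_n)$. We do not treat Bessel-type subgroups, which are covered in the Gan–Gross–Prasad case by [C].

The Steinberg representation $\mathrm{St}$ of $G=\mathrm{SL}_2(F)$ shows that the hypotheses matter.

- Its coefficients lie in $L^{1+\epsilon}(G)$ for all $\epsilon>0$, but $\operatorname{Ext}^1_G(\mathrm{St},\mathbb C)\neq0$. So the integrability exponent in Theorem 2 is optimal.
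- If $H$ is the upper unipotent subgroup, then $L^2(X)$ is tempered. The summand $\mathrm{St}$ of $\mathcal S(G)$ is killed by $I$, although $\mathrm{St}_H\ne0$. So convex cocompactness cannot be dropped from Theorem 1.

### Method

We use the coefficient systems of Schneider and Stuhler [SS]. The contractions in [M], [OS3] and [BS] move chains towards a base point. We instead cone a chain off at *every* cell and add the results with Euler characteristic weights. This lifts the support projection of Meyer and Solleveld [MS] to a chain homotopy. The homotopy is $H$-equivariant and each of its terms involves a single idempotent, so matrix coefficients control its convergence.

## 2. Cells and idempotents

Write $\mathcal B=\mathcal B_{\rm red}\times E$, where $G$ acts on the Euclidean space $E$ through a crystallographic group. The $G$-translates of the coordinate hyperplanes of a lattice basis cut $E$ into bounded faces. A *cell* is the product of such a face with a facet of $\mathcal B_{\rm red}$. Cells are relatively open, and in each apartment they are the faces of a locally finite hyperplane arrangement. Fix an integer $D$ larger than all their diameters.

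Write $\sigma\le\tau$ if $\sigma\subset\bar\tau$. The *Tits product* $\tau\sigma$ is the cell containing $(1-t)y+tx$ for $y\in\tau$, $x\in\sigma$ and small $t>0$. Comparing sign vectors in an apartment gives
$$\tau\le\tau\sigma,\qquad\text{and for }\sigma\le\sigma':\quad \sigma\sigma'=\sigma',\quad(\tau\sigma)\sigma'=\tau\sigma',\quad\tau\sigma\le\tau\sigma'.\tag{2}$$

For $a=(x,t)\in\mathcal B\times[0,\infty)$, let $U_a=U_{x,t}$ be the Moy–Prasad subgroup of depth $t+$ at $x$ in the identity component. We use the following properties; see [MP], [SS, Ch. I] and [KP, Ch. 13].

- **(U1)** $U_{x,t}$ is compact open and fixes the closed cell of $x$ pointwise. The family is equivariant under $G$ and under $F$-automorphisms. For fixed $x$ it decreases in $t$ and is a neighbourhood basis of $1$.
- **(U2)** On bounded sets $a\mapsto U_a$ takes finitely many values, and $U_a\subset U_c$ for all $c$ near $a$. For integer $t$, the group $U_{x,t}$ depends only on the cell of $x$.
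- **(U3)** $U_c\subset U_aU_b$ if $c$ lies on the geodesic $[a,b]$ in $\mathcal B\times[0,\infty)$.

Property (U3) is usually stated at constant depth, so we give the argument. Let $a=(x,t)$ and $b=(x',t')$. Taking inverses, we may assume $t\le t'$. Work in an apartment containing $x$ and $x'$. There, $U_{y,s}$ is generated by a subgroup of the minimal Levi subgroup that decreases in $s$, and by one subgroup of each root group that increases in $\alpha(y)-s$.

Call a root *large* if $\alpha(x'-x)>t'-t$. The pieces of $U_c$ for large roots lie in $U_b$, and all the other pieces lie in $U_a$. Choose a positive system on which $\alpha(x'-x)\ge0$. Large roots are positive, and by the commutator relations their pieces generate a normal subgroup of the positive part $U_c^+$. The Iwahori factorization $U_c=U_c^-U_c^0U_c^+$ now gives (U3).

Let $e_a\in\mathcal H(G)$ be the normalized Haar measure of $U_a$. By (U3),
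$$e_ae_ce_b=e_ae_b\qquad(c\in[a,b]).\tag{3}$$
When an integer depth $r\ge0$ is fixed, we write $U_\sigma$ and $e_\sigma$ for a cell $\sigma$. By (U2), $U_\sigma\subset U_\tau$ if $\sigma\le\tau$. Hence
$$e_{\tau\sigma}e_\sigma=e_\tau e_{\tau\sigma}e_\sigma=e_\tau e_\sigma.\tag{4}$$

## 3. The homotopy

For a convex set $Z\subset\mathcal B$, let $P(Z)$ be the set of cells that meet $Z$. It is closed under the Tits product. Define integers $m_Z(\tau)$ recursively by
$$m_Z(\tau)=0\quad(\tau\notin P(Z)),\qquad\sum_{\tau\le\omega}m_Z(\tau)=1\quad(\omega\in P(Z)).$$
The number $m_Z(\tau)$ depends only on which faces of $\tau$ meet $Z$. So it is bounded independently of $Z$ and $\tau$.

The next lemma is a version, for convex sets, of the Witt identities for hyperplane arrangements (cf. [AM]).

**Lemma 4.** *Let $\sigma\in P(Z)$ and let $\omega$ be a cell. Then $\sum_{\tau:\,\tau\sigma=\omega}m_Z(\tau)$ equals $1$ if $\omega=\sigma$, and $0$ otherwise.*

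*Proof.* Only faces of $\omega$ occur in the sum. We have $\tau\sigma=\sigma$ exactly when $\tau\le\sigma$, which settles the first case.

Let $\omega\ne\sigma$, and work in an apartment containing both. Choose $x\in\sigma\cap Z$, and choose a point of $Z$ in each face of $\omega$ that meets $Z$. Let $\Pi\subset Z$ be the convex hull of these points.

Let $\chi$ be the additive Euler characteristic of semialgebraic sets. It is $1$ on nonempty compact polytopes. Therefore the numbers $\chi(\Pi\cap\tau)$, for $\tau\le\omega$, satisfy the recursion defining $m_Z(\tau)$. So our sum equals $\chi(\Sigma)$, where
$$\Sigma=\{y\in\Pi:(1-t)y+tx\in\omega\text{ for all small }t>0\}.$$

We have $x\notin\Sigma$. An open ray from $x$ that meets $\Sigma$ meets $\omega$ in an interval $(a,b)$ and meets $\Pi$ in an interval $(0,c]$. It therefore meets $\Sigma$ in $(a,\min(b,c)]$, which has Euler characteristic $0$. Fubini's theorem for $\chi$ [vdD, Ch. 4], applied to radial projection from $x$, gives $\chi(\Sigma)=0$. ∎

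Put $P=P(Y)$. Let $\Delta_n$ be the set of chains $\xi=(\xi_0<\dots<\xi_n)$ in $P$, and let $\Delta_{-1}$ consist of the empty chain. A weakly increasing sequence with a repetition counts as zero. For $n\geq0$, the group $H$ acts on $\Delta_n$ with finitely many orbits and with compact open stabilizers $H_\xi$.

For a smooth $G$-module $V$, put $C_n(V)=\mathbb C[\Delta_n]\otimes V$ for $n\ge-1$, with the simplicial boundary $\partial$. Fix a depth $r$, and write $U_\xi=U_{\xi_n}$ and $e_\xi=e_{\xi_n}$. Define a subcomplex by
$$C_n^r(V)=\bigoplus_{\xi\in\Delta_n}\xi\otimes e_\xi V\quad(n\ge0),\qquad C^r_{-1}(V)=V_r:=\sum_{\sigma\in P}e_\sigma V .$$
These subcomplexes increase with $r$ and exhaust $C_\bullet(V)$.

For $\tau\in P$, write $\tau\xi=(\tau\xi_0,\dots,\tau\xi_n)$ and define
$$L_\tau(\xi\otimes v)=\tau\xi\otimes e_\tau v,\qquad s_\tau(\xi\otimes v)=(\tau,\tau\xi)\otimes e_\tau v .$$
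By (2), these sequences are weakly increasing.

Say that $z=\xi\otimes v\in C_n^r(V)$ is *based at* $\sigma\in P$ if either $n\geq0$ and $\sigma=\xi_0$, or $n=-1$ and $v\in e_\sigma V$. Such elements span the complex.

**Lemma 5.** *The operators $L_\tau$ and $s_\tau$ preserve $C^r_\bullet(V)$, and $\partial s_\tau+s_\tau\partial=L_\tau$. If $z$ is based at $\sigma$, then*
$$L_\tau z=L_{\tau\sigma}z,\qquad L_\sigma z=z .$$

*Proof.* For $v\in e_{\xi_n}V$, (4) gives $e_\tau v=e_{\tau\xi_n}v$. This proves the first assertion, which is clear in degree $-1$. The homotopy formula is the usual formula for the boundary of a cone. Finally, $(\tau\xi_0)\xi_i=\tau\xi_i$ and $\xi_0\xi_i=\xi_i$ by (2), while $e_\sigma v=v$ and $e_\tau v=e_{\tau\sigma}v$ by (4). ∎

Let $Z\subset Y$ be bounded and convex, and let $z$ be based at $\sigma\in P(Z)$. Grouping terms according to the value of $\tau\sigma$, Lemmas 4 and 5 give
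$$\sum_\tau m_Z(\tau)L_\tau z=z.\tag{5}$$
Taking $Z$ large shows that $C^r_\bullet(V)$ is exact. In particular, $\mathbb C[\Delta_{\ge0}]\to\mathbb C$ is a projective resolution of smooth $H$-modules.

Fix a finite set $\mathcal R$ of representatives for $H\backslash P$. For summable functions $\Phi$ on $P$ we have
$$\sum_{\tau\in P}\Phi(\tau)=\sum_{\tau\in\mathcal R}\frac1{\operatorname{vol}H_\tau}\int_H\Phi(h^{-1}\tau)\,dh.\tag{6}$$
Also $hs_{h^{-1}\tau}=s_\tau h$ for $h\in H$. Square brackets will denote classes in $H$-coinvariants.

## 4. Proof of Theorem 2

Put $Q^r_n=(C_n^r(V)\otimes W)_H$. For $n\ge0$, this is a finite sum of spaces $(e_\xi V\otimes W)_{H_\xi}$. These are finite-dimensional by admissibility, because $H\cap U_\xi$ acts trivially on $e_\xi V$. The space $Q^r_{-1}$ is a quotient of $Q^r_0$.

For a based element $z=\xi\otimes v$ and $w\in W$, define
$$s[z\otimes w]=\sum_{\tau\in P}m_Y(\tau)[s_\tau z\otimes w]
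=\sum_{\tau\in\mathcal R}\frac{m_Y(\tau)}{\operatorname{vol}H_\tau}\int_H\big[(\tau,\tau(h\xi))\otimes e_\tau hv\otimes hw\big]\,dh.\tag{7}$$

We check absolute convergence. Only finitely many chains $\eta=(\tau,\tau(h\xi))$ occur, since they start in $\mathcal R$. For the relevant $\eta$ we have $e_\tau hv=e_\eta hv$. If $\lambda$ is a linear form on $Q^r_{n+1}$, then
$$v'\otimes w'\longmapsto\lambda[\eta\otimes e_\eta v'\otimes w']$$
is invariant under $U_\eta\times(H\cap U_\eta)$. By admissibility it belongs to $\tilde V\otimes\tilde W$. So the coordinates of the integrand are dominated by finitely many of the integrable functions in the hypothesis.

The sum is $H$-invariant in $z\otimes w$, so it defines $s:Q^r_n\to Q^r_{n+1}$ for all $n\ge-1$. By Lemma 5,
$$(\partial s+s\partial)[z\otimes w]=\sum_\tau m_Y(\tau)[L_\tau z\otimes w].$$
This series converges absolutely, so we may regroup it as in (5). Its sum is $[z\otimes w]$. Thus $Q^r_\bullet$ is exact.

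Taking the direct limit over $r$ gives $H_n(H,V\otimes W)=0$ for $n>0$. The projective resolution $C_{\ge0}(V)\to V$ identifies $\operatorname{Ext}^n_H(V,\tilde W)$ with the dual of this space.

Now let $y\in V\otimes W$ satisfy $\beta(y,\cdot)=0$. Choose $r$ with $y\in V_r\otimes W$. In degree $-1$, the chain in (7) is just $(\tau)$ and does not depend on $h$. So every coordinate of $s[y]$ is a value of $\beta(y,\cdot)$. Hence $s[y]=0$ and $[y]=\partial s[y]=0$. Replacing $V$ and $W$ by their contragredients gives nondegeneracy on the other side. ∎

## 5. Proof of Theorem 1(a)–(c)

Under temperedness alone, the series (7) need not converge for $V=\mathcal S(G)$. We therefore truncate it, prove polynomial bounds, and telescope. Then we let the depth vary.

### 5.1. Temperedness

Write $\|f\|_{\rm red}$ for the norm in the reduced $C^*$-algebra. By [V], for each compact open $U$ there are $C,N$ with $\|f\|_{\rm red}\le C\|f\|_N$ for all bi-$U$-invariant $f$.

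**Lemma 6.** *$L^2(X)$ is tempered if and only if $f\mapsto\int_Hf$ extends to a bounded functional on $\mathcal S(G)$. In that case, for each $U$ there are $C,N$ such that*
$$\big\|I|f|\big\|_{L^2(X)}\le C\|f\|_N\qquad\text{for all bi-}U\text{-invariant }f\in\mathcal S(G).\tag{8}$$

*Proof.* Suppose $L^2(X)$ is tempered, and let $e_U$ be the idempotent of $U$. For bi-$U$-invariant $f\in\mathcal H(G)$ we have $If=(Ie_U)*f$. So $\|If\|_{L^2}\le\|Ie_U\|_{L^2}\|f\|_{\rm red}$. Monotone convergence gives (8). Evaluation at a point is continuous on $L^2(X)^U$, so the functional extends.

For the converse we use the spectral radius argument of [CHH]. Let $f,a\in\mathcal H(G)$ with $\phi=If$ of norm one, and put $b=a*a^*$. The functions $f*b^n*f^*$ are bi-invariant under a fixed subgroup and are supported where $\ell\le Cn$. Hence
$$\|\phi*a\|^{2n}\le\langle\phi*b^n,\phi\rangle=\int_Hf*b^n*f^*\le C'n^N\|f*b^n*f^*\|_{L^2}\le C''n^N\|a\|_{\rm red}^{2n}.$$
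Letting $n\to\infty$ gives $\|\phi*a\|\le\|a\|_{\rm red}$. Such $\phi$ are dense in the unit sphere, so $L^2(X)$ is tempered. ∎

From now on $L^2(X)$ is tempered, and $V=\mathcal S(G)$ with the left translation action. For $n\geq0$, averaging over stabilizers gives identifications
$$\bar C_n:=C_n(V)_H=\bigoplus_{\xi\in H\backslash\Delta_n}V^{H_\xi},\qquad \bar C_n^r:=C_n^r(V)_H=\bigoplus_{\xi\in H\backslash\Delta_n}(e_\xi V)^{H_\xi}.$$
These finite sums inherit the bornology and the norms $\|\cdot\|_k$. The boundary maps are continuous for each of these norms. The complex $\bar C_{\geq0}$ represents $\mathbb C\mathbin{\hat\otimes}^{\mathbb L}_HV$.

Augment both complexes by $I[\sigma\otimes f]=If$. In degree $-1$, put $\bar C_{-1}=\mathcal S(X)$ and $\bar C^r_{-1}=I(\bar C_0^r)$, the latter with the quotient bornology from $\bar C_0^r$. Part (a) asserts that $\bar C_\bullet$ has a bounded contraction.

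### 5.2. Truncation

Fix $r$, and let $K$ be the stabilizer of $o$. For an integer $R\ge0$, put
$$\mu_{\tau,R}(g)=m_{Y\cap B(go,R)}(\tau),$$
where $B(go,R)$ is the closed ball. These functions are uniformly bounded and right $K$-invariant. They vanish unless $d(go,\tau)\le R$, and $\mu_{h\tau,R}(hg)=\mu_{\tau,R}(g)$ for $h\in H$.

Moreover, $\mu_{\tau,R}$ is left $U_\omega$-invariant whenever $\omega\ge\tau$. Indeed, $u\in U_\omega$ fixes $\bar\tau$ pointwise, so $B(ugo,R)$ and $B(go,R)$ have the same intersection with $\bar\tau$. Thus multiplication by $\mu_{\tau,R}$ commutes with $e_\omega$.

We therefore have $H$-equivariant operators on $C^r_\bullet(\mathcal H(G))$,
$$s_R=\sum_{\tau\in P}\mu_{\tau,R}\,s_\tau,\qquad T_R=\sum_{\tau\in P}\mu_{\tau,R}\,L_\tau=\partial s_R+s_R\partial .$$
The sums are finite on each element, since $\mu_{\tau,R}e_\tau f=e_\tau(\mu_{\tau,R}f)$. Both operators commute with right translation by $K$, and $T_R$ is a chain map.

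If $z=\xi\otimes f$ is based at $\sigma$, Lemma 5 gives
$$T_Rz=\sum_\omega\omega\xi\otimes e_\omega\Big(\sum_{\tau\sigma=\omega}\mu_{\tau,R}\,f\Big).$$
Applying Lemma 4 at each $g\in\operatorname{supp}f$, we obtain
$$T_Rz=z\quad\text{if }d(go,\sigma)\le R-D\text{ for all }g\in\operatorname{supp}f.\tag{9}$$

The term $\mu_{\tau,R}L_\tau z$ is based at a cell $\ge\tau$, and its coefficient is supported where $d(go,\tau)\le R$. So (9) gives
$$T_{R'}T_R=T_R\qquad(R'\ge R+D).\tag{10}$$

### 5.3. Polynomial bounds

Fix an open subgroup $U\subset K$, and consider right $U$-invariant coefficients. The constants and the exponent $N$ below may depend on $r$ and $U$, but not on $R$.

Let $\xi$ be one of our orbit representatives or the empty chain, and let $f\in\mathcal H(G)$ be such that $\xi\otimes f$ is based at one of finitely many fixed cells. By (6),
$$[s_R(\xi\otimes f)]=\sum_{\tau\in\mathcal R}\frac1{\operatorname{vol}H_\tau}\int_H\big[(\tau,\tau(h\xi))\otimes\mu_{\tau,R}\,e_\tau hf\big]\,dh.\tag{11}$$
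Collect the terms belonging to each of the finitely many chains that occur. Each resulting coefficient is bounded pointwise by a constant times
$$\psi=1_{\{g:\,d(go,\tau)\le R\}}\cdot e_\tau\phi,\qquad\phi=I|f|,$$
where $\phi$ is viewed as a function on $G$.

The function $\psi$ is nonnegative, left $U_\tau$-invariant and right $U$-invariant, and $\ell\le R+C$ on its support. Applying (8) to $\psi$ gives
$$\|\psi\|_{L^2}^2=\int_G\psi\phi=\langle I\psi,\phi\rangle_{L^2(X)}\le C(1+R)^N\|\psi\|_{L^2}\|\phi\|_{L^2(X)}.$$
Applying (8) to $f$ as well, we get $\|\psi\|_k\le C_k(1+R)^{k+N}\|f\|_N$.

This bounds (11) in every degree, including degree $-1$. Since $T_R=\partial s_R+s_R\partial$, we conclude that
$$\|s_Rz\|_k+\|T_Rz\|_k\le C_k(1+R)^{k+N}\|z\|_N\tag{12}$$
for compactly supported, right $U$-invariant $z\in\bar C_n^r$ with $n\ge0$. By density, the operators, the identities between them, and (12) extend to all Schwartz coefficients.

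For the empty chain, (11) equals $p_R(If)$, where
$$p_R\phi=\sum_{\tau\in\mathcal R}(\operatorname{vol}H_\tau)^{-1}[\tau\otimes\mu_{\tau,R}\,e_\tau\phi].$$
So on $\bar C_0^r$ we have
$$T_R=\partial s_R+p_RI,\qquad IT_R=Ip_RI.\tag{13}$$

### 5.4. A contraction at fixed depth

Let $z\in\bar C_n^r$ be right $U$-invariant, with $n\geq 0$. Write $z=z'+z''$, where $z'$ is obtained by restricting the $\xi$-component to $\{g:d(go,\xi_0)\le R-D\}$. This set is left invariant under $H_\xi$ and $U_\xi$, so $z'\in\bar C_n^r$.

By (9), $T_Rz'=z'$. On the support of $z''$ we have $\ell\ge(1+R)/C$. Hence (12) gives, for all $j$ and $k$,
$$\|T_Rz-z\|_k=\|T_Rz''-z''\|_k\le C_{j,k}(1+R)^{-j}\|z\|_{k+2N+j}.\tag{14}$$

Put $T_{-1}=0$ and
$$S=\sum_{R\ge0}s_{R+D}(T_R-T_{R-1}).$$
By (12) and (14), the $R$-th term applied to $z$ has $k$-norm at most $C_k(1+R)^{-2}\|z\|_{k+4N+2}$. So $S$ is a bounded operator.

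In degrees $n\ge1$, (10) and (14) give
$$\partial S+S\partial=\sum_RT_{R+D}(T_R-T_{R-1})=\sum_R(T_R-T_{R-1})=1.$$
In degree $0$, the same computation and (13) give
$$1-\partial S=\sum_Rp_{R+D}\,I\,(T_R-T_{R-1}).$$
By (13) again, this vanishes on $\ker I$. It therefore equals $S_{-1}I$ for a bounded map $S_{-1}:\bar C^r_{-1}\to\bar C^r_0$. Applying $I$ shows that $IS_{-1}=1$.

Thus **the augmented complex $\bar C^r_\bullet$ has a bounded contraction for every $r$.** Taking the union over $r$, we see that $\bar C_\bullet$ is exact. In particular, $I$ identifies the algebraic coinvariants $V_H$ with $\mathcal S(X)$.

### 5.5. Varying the depth

To glue these contractions we need a splitting lemma. Its proof is modelled on the theory of minimal $K$-types [MP].

**Lemma 7.** *Fix $r$ and a compact open subgroup $U$. There are finitely many $\tau_i\in P$ and elements $a_i,b\in\mathcal H(G)$ such that*
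$$e_U=\sum_ie_{\tau_i}a_i+b,\qquad e_\tau b=0\quad\text{for all }\tau\in P.$$

*Proof.* Give $\mathcal H=\mathcal H(G)$ the $L^2$ inner product. For real $t\geq0$, put $\mathcal H_t=\sum_{y\in Y}e_{y,t}\mathcal H$. These spaces increase and exhaust $\mathcal H$. It suffices to show that $\mathcal H=\mathcal H_r+\mathcal H_r^\perp$.

First we show that $t\mapsto\mathcal H_t$ is a right-continuous step function. Write $Y=H\Omega$ with $\Omega$ compact. On $\Omega\times[0,T]$, the function $a\mapsto U_a$ takes finitely many values $J_i$. By (U2), the subset where $U_a\subset J_i$ is closed, so the depth attains a minimum $t_i$ on it. For $t\le T$, the space $\mathcal H_t$ is generated under $H$ by the spaces $\mathcal H^{J_i}$ with $t_i\le t$. This proves the claim.

By induction over the jumps after $r$, it now suffices to prove
$$\mathcal H_t\subset\mathcal H_{<t}+\mathcal H_{<t}^\perp\qquad(t>0),$$
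where $\mathcal H_{<t}=\bigcup_{t'<t}\mathcal H_{t'}$.

Let $a=(x,t)$ with $x\in Y$, and let $v\in e_a\mathcal H$. Choose a ball around $a$ on which $U_a\subset U_c\subset\operatorname{Stab}_G(x)$, and let $\mathcal N$ be its intersection with $Y\times[0,t)$. Let $\mathcal E$ be the finite-dimensional span of $\operatorname{Stab}_G(x)v$.

Write $v=v'+v''$, where $v'$ is the orthogonal projection of $v$ to $\sum_{c\in\mathcal N}e_c\mathcal E$. Then $v'\in\mathcal H_{<t}\cap e_a\mathcal H$. Consequently $e_av''=v''$, and $e_cv''=0$ for $c\in\mathcal N$.

For any $a'\in Y\times[0,t)$, convexity of $Y$ gives a point $c\in\mathcal N\cap[a,a']$. By (3),
$$e_{a'}v''=e_{a'}e_av''=e_{a'}e_ce_av''=0.$$
So $v''\perp\mathcal H_{<t}$. ∎

Lemma 7 shows that $V=V_r\oplus V_r^\perp$. The projection $u:V\to V_r$ is $H$-equivariant, and $uf=\sum_ie_{\tau_i}a_if$ for left $U$-invariant $f$. So $u$ descends to a retraction of $V_H=\mathcal S(X)$ onto $\bar C^r_{-1}$. This retraction is bounded, because
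$$I(uf)=I\Big(\sum_i[\tau_i\otimes e_{\tau_i}a_if]\Big).$$
In degrees $\ge0$, the idempotents $e_\xi$ give bounded retractions. Altogether we have a bounded degreewise retraction $q:\bar C^{r+1}_\bullet\to\bar C^r_\bullet$.

Let $\kappa$ and $S$ be bounded contractions of $\bar C^r_\bullet$ and $\bar C^{r+1}_\bullet$. Then $\rho=\partial\kappa q+\kappa q\partial$ is a chain retraction onto $\bar C^r_\bullet$. So
$$\kappa\rho+S(1-\rho)$$
is a bounded contraction of $\bar C^{r+1}_\bullet$ that extends $\kappa$.

By induction we obtain a contraction of $\bar C_\bullet$. It is bounded, since every bounded subset of $\bar C_n$ is bounded in some $\bar C_n^r$. This proves (a).

### 5.6. Proof of (b) and (c)

Each $V^{H_\xi}$ is a direct summand of the projective right module $\mathcal S(G)$. So by (a), $\bar C_{\geq0}\to\mathcal S(X)$ is a projective resolution.

The same complex formed with $\mathcal H(G)$ is a projective resolution of $C_c^\infty(X)$. This is because $\mathcal H(G)$ is a projective $H$-module with coinvariants $C_c^\infty(X)$. Moreover,
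$$\operatorname{Hom}_{\mathcal S(G)}(\mathcal S(G),M)=\varprojlim_UM^U=\operatorname{Hom}_G(\mathcal H(G),M).$$
Restriction therefore identifies the two Hom complexes. This proves (b).

For (c), use (7) with $V=\mathcal S(G)$ and $W=\mathbb C$. If $\xi\otimes f$ is based at $\sigma$, the coefficient in the integrand is $(e_\tau*\delta_h*e_\sigma)*f$. The standard comparison of $\Xi$ with volumes of double cosets [M, §2] gives, for some fixed $k_0$,
$$\|e_\tau*\delta_h*e_\sigma\|_k\le C_k\,\ell(h)^k\operatorname{vol}(U_\tau hU_\sigma)^{-1/2}\le C_k'\,\ell(h)^{k+k_0}\,\Xi(h).$$
Since convolution is bounded, (7) converges absolutely. It defines a bounded operator $s$ that commutes with right translations. As in §4, $\partial s+s\partial=1$, and in degree $-1$ the element $sf$ depends only on $If$.

So each $\bar C^r_\bullet$ has a bounded $G$-equivariant contraction. The gluing in §5.5 preserves this equivariance. By density of $\mathcal H(G)$, bounded $G$-maps are $\mathcal S(G)$-linear. Hence $\mathcal S(X)$ is a direct summand of the projective module $\bar C_0$. ∎

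## 6. Symmetric spaces: proof of Theorem 1(d)

Put $\ell_X(Hg)=\min_{h\in H}\ell(hg)$. The Harish-Chandra Schwartz space $\mathcal C(X)$ is the union over $U$ of the Fréchet spaces
$$\{\phi\in L^2(X)^U:\ell_X^k\phi\in L^2(X)\text{ for all }k\}.$$
Since $\ell_X^k|If|\le I(\ell^k|f|)$, (8) shows that $I:\mathcal S(G)\to\mathcal C(X)$ is bounded. We must lift bounded sets.

We may choose the metric and the base point so that $\theta$ acts isometrically on $\mathcal B$ and fixes $o$. As $2\ne0$, the standard map $Hg\mapsto\theta(g)^{-1}g$ is a closed embedding $X\to G$. If $go$ is within bounded distance of $\mathcal B^\theta$, then $\theta(g)^{-1}g$ lies in a compact set, and hence so does $Hg$. Thus $\mathcal B^\theta=H\Omega$ with $\Omega$ compact.

For $g\in G$, the midpoint $y$ of $[go,\theta(g)o]$ is the point of $\mathcal B^\theta$ nearest to $go$. Call $g$ *reduced* if $y\in\Omega$. Every coset $Hg$ has a reduced representative, and
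$$\ell(g)\le\ell_X(Hg)+C\qquad(g\text{ reduced}).\tag{15}$$

We need the following form of the wavefront lemma (cf. [SV, §5.3]).

**Lemma 8.** *For each open subgroup $U\subset K$ there is an open subgroup $U'\subset K$ such that $U'g\subset HgU$ for all reduced $g$.*

*Proof.* Fix a faithful representation of $G\rtimes\langle\theta\rangle$. Squaring is a local homeomorphism of $G$ at $1$, with inverse given by the binomial series. Choose $r$ so large that this series maps $U_{o,r}$ into $U$. The square root commutes with conjugation, with $\theta$, and with inversion. So if $c\in gU_{o,r}g^{-1}$ and $\theta(c)=c^{-1}$, then
$$c=\theta(w)^{-1}w,\qquad w=c^{1/2}\in gUg^{-1}.$$

Put $U'=K\cap\bigcap_{y\in\Omega}U_{y,r}$, which is open by (U2). Let $g$ be reduced, with $x=go$ and midpoint $y$, and let $u\in U'$. By (U3),
$$z:=\theta(u)^{-1}u\in U_{y,r}\subset\theta(U_{x,r})\,U_{x,r}.$$
Write $z=\theta(a)^{-1}b$ with $a,b\in U_{x,r}$. Since $\theta(z)=z^{-1}$, the element $c=ba^{-1}=\theta(a)za^{-1}$ satisfies $\theta(c)=c^{-1}$.

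With $w$ as above, we get $\theta(u)^{-1}u=\theta(wa)^{-1}wa$. Hence $u\in Hwa\subset HgUg^{-1}$. ∎

Let $\phi\in\mathcal C(X)$ be $U$-invariant, and choose reduced representatives $g$ for $H\backslash G/U$. By Lemma 8, $U'gU\subset HgU$. So $I(1_{U'gU})=c_g1_{HgU}$ for a constant $c_g$, and
$$c_g\ge\operatorname{vol}_H(H\cap U'),\qquad\operatorname{vol}_G(U'gU)=c_g\operatorname{vol}_X(HgU).$$

Put $f=\sum_g\phi(Hg)\,c_g^{-1}1_{U'gU}$. Then $If=\phi$, and $f$ is bi-invariant under $U\cap U'$. The summands have disjoint supports, so (15) gives
$$\|f\|_k^2\le C_k\sum_g|\phi(Hg)|^2\,\ell_X(Hg)^{2k}\,c_g^{-1}\operatorname{vol}_X(HgU)\le C_k'\|\ell_X^k\phi\|^2_{L^2(X)}.$$
Thus bounded sets lift, and $\mathcal S(X)=\mathcal C(X)$ as bornological modules. ∎
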